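# The 't Hooft expansion at finite N: zero-free regions, Borel summability and (2g)! bounds for multi-matrix integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We control multi-matrix integrals at small complex coupling, uniformly in the matrix size $N$. Every stable quartic Hermitian multi-matrix model, including the massive Yang–Mills matrix model, is Borel summable uniformly in $N$. So is every coercive polynomial model, in the Borel–Leroy sense. No convexity or cutoff is needed. Polynomial integrals over the classical compact groups have a zero-free disc independent of $N$ and of the number of matrices. In particular, the strong coupling series of lattice Yang–Mills theory converges in a fixed disc of 't Hooft couplings. In the Hermitian and unitary cases, the genus expansion has remainder at most $C^G(2G)!\,N^{-2G}$.

## 1. Introduction

Abdesselam and Anderson [AA] used a tree formula from constructive field theory to bound the number of colored planar maps, and deduced that the planar generating functions converge. They raised the questions of higher genus and of Haar unitary matrices. Behind both lies the problem of controlling the whole free energy $N^{-2}\log Z_N$ on a complex domain independent of $N$. The difficulty is cancellation: $Z_N$ can be smaller than the integral of the modulus of its integrand by a factor $e^{-cN^2}$, and one must show that it is not zero.

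### Previous results

*Hermitian models.* For real couplings, the genus expansion to each fixed order is due to Ercolani and McLaughlin [EM] for one matrix. For several matrices, the limit and the expansion are known under convexity, cutoff or trapping hypotheses [GM1, M, GM2, PS]. For complex couplings, Rivasseau [Ri] and Gurau–Krajewski [GK] proved uniform Borel summability of the quartic one-matrix model. Krajewski, Rivasseau and Sazonov [KRS] proved uniform analyticity for $\operatorname{Tr}X^{2p}$. These constructive proofs rely on an intermediate field or a one-matrix change of variables.

*Unitary models.* For real actions, the limit and the expansion to each fixed order were established in [CGM, GN, B]. For complex parameters, Novak [No] treated the Harish-Chandra–Itzykson–Zuber and Brézin–Gross–Witten integrals; see [GGN] for the non-vanishing problem. For a general potential, the known zero-free neighborhood depends on $N$ [B, §2.1].

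*Lattice Yang–Mills theory.* In 't Hooft scaling, the cluster expansion of Osterwalder and Seiler [OS] requires $|\beta|<c/N^2$. For small real $\beta$ independent of $N$, Chatterjee [Ch] and Jafarov [J] solved the $N=\infty$ theory. Shen–Zhu–Zhu [SZZ] and Nissim [Ni] proved uniqueness of the infinite volume limit and a mass gap at finite $N$. Cao, Nissim and Sheffield proved an area law with an $N$-independent rate for $\beta<c/N$ [CNS1], and with a rate that decays in $N$ for $\beta<c$ [CNS2].

### New results

Write $\operatorname{tr}=N^{-1}\operatorname{Tr}$. Let $\|\cdot\|$ be the operator norm and $\|\cdot\|_q$ the unnormalized Schatten norm.

Let $W\in\mathbb C\langle x_1,\dots,x_d\rangle$ have degree $2p\ge4$, no constant term, and top homogeneous part $W_{2p}$. Assume one of the following, for Hermitian tuples $X$ of all sizes.

- **(Q)** $p=2$, $W$ has no cubic terms, and $\operatorname{Tr}W_4(X)\ge0$.
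- **(C)** $\operatorname{Tr}W_{2p}(X)\ge c\sum_e\operatorname{Tr}X_e^{2p}$ for some $c>0$.

Condition (Q) allows flat directions, as in $W=-\sum_{e<f}[x_e,x_f]^2$. For independent GUE matrices with entries of variance $1/N$, and small $\lambda>0$, put
$$Z_N(\lambda)=\mathbb E\,e^{-\lambda N\operatorname{Tr}W(X_1,\dots,X_d)}.$$
Wick's formula gives the formal series $N^{-2}\log Z_N\sim\sum_{n\ge1}a_n(N)\lambda^n$, with $a_n(N)=\sum_g a_{n,g}N^{-2g}$. The series $F^{(g)}(\lambda)=\sum_n a_{n,g}\lambda^n$ is the generating function of connected colored maps of genus $g$.

**Theorem 1.** For $0<\delta<1$ there are $\rho,C>0$, depending only on $W$ and $\delta$, with the following property. For every $N\ge1$, $Z_N$ continues analytically to the sector
$$\Sigma=\{0<|\lambda|<\rho,\ |\arg\lambda|<(p+1)\pi/2-\delta\}$$
of the Riemann surface of the logarithm. There $Z_N=e^{N^2F_N}$ with $F_N$ holomorphic. All the series $F^{(g)}$ converge for $|\lambda|<\rho$, and for $n,G\ge1$ and $\lambda\in\Sigma$,
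$$\Big|F_N(\lambda)-\sum_{k<n}a_k(N)\lambda^k\Big|\le C^n\Big(1+\frac nN\Big)^{(p-1)n}|\lambda|^n,\tag{1}$$
$$\Big|F_N-\sum_{g<G}N^{-2g}F^{(g)}\Big|\le C^G(2G)!\,N^{-2G}.\tag{2}$$

By Watson's theorem [So] in the variable $\lambda^{1/(p-1)}$, (1) gives uniform summability. The series $B_N(u)=\sum a_n(N)u^n/((p-1)n)!$ converges near $0$ and continues along the positive axis, and
$$F_N(\lambda)=\int_0^\infty e^{-t}B_N(\lambda t^{p-1})\,dt$$
on an interval $(0,\rho')$ independent of $N$. Taking $G$ to be a small multiple of $N$ in (2) gives an error $O(e^{-cN})$.

Next let $K\subset U(N)$ be $U(N)$, $SU(N)$ with $N\ge2$, $SO(N)$ with $N\ge3$, or $Sp(N/2)$. Let $(U_e)_{e\in E}$ be finitely many independent Haar elements of $K$. A *word* is a product of *letters* $U_e^{\pm1}$ and arbitrary fixed matrices of norm at most $1$. Its degree is its number of letters, and $\deg_e$ counts those with index $e$. Consider a finite sum with complex coefficients
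$$V=\sum_w c_ww,\qquad 1\le\deg w\le D,\qquad \sum_w|c_w|\deg_ew\le1\quad\text{for all }e.\tag{3}$$

**Theorem 2.**

(a) For $|z|\le z_0=e^{-3D}/32$ we have $\mathbb E\,e^{zN\operatorname{Tr}V}=e^{|E|N^2F_N(z)}$, where $F_N$ is holomorphic, $F_N(0)=0$ and $|F_N|\le1/32$.

(b) For $n\ge2$ words of positive degrees with sum $m$, and for every $N$, the joint cumulant satisfies
$$|\kappa(\operatorname{Tr}w_1,\dots,\operatorname{Tr}w_n)|\le N^{2-n}e^{3m}(32m)^{n-1}.$$

(c) For $U(N)$ and $SU(N)$, (2) holds on a disc $|z|\le z_1$, with $z_1>0$ and $C$ depending only on $D$. The $F^{(g)}$ are convergent power series, the same for both groups. They depend on $N$ only through normalized traces of products of the fixed matrices.

Part (b) is a finite-$N$ Haar analogue of the planar bound in [AA]. The factorial in (c) is sharp (§6).

For lattice Yang–Mills theory on $\mathbb Z^d$, $d\ge2$, let $E$ be a finite set of edges, and fix the remaining edge variables in $K$. The weight is the exponential of $\frac{\beta N}2\sum_p\operatorname{Tr}(U_p+U_p^{-1})$, summed over unoriented plaquettes meeting $E$. For a loop $\ell$, let $W_\ell=\operatorname{tr}U_\ell$.

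**Corollary 3.** There is $\beta_0(d)>0$, independent of $N$, such that the following holds for complex $\beta$ with $q=|\beta|/\beta_0<1$. No partition function vanishes. As $E$ exhausts the lattice, expectations of products of Wilson loops converge to the sums of their strong coupling series, for any boundary conditions. In the limit,
$$|\langle W_\ell W_{\ell'}\rangle-\langle W_\ell\rangle\langle W_{\ell'}\rangle|\le2e^{3|\ell|+3|\ell'|}q^{\operatorname{dist}_\infty(\ell,\ell')}.$$
For $U(N)$ and $SU(N)$ we also have $|\langle W_\ell\rangle|\le e^{3|\ell|}q^{\operatorname{area}(\ell)}$. For $SU(N)$ one may take $\beta_0=1/(90(d-1))$.

Here $\operatorname{area}(\ell)$ is the least number of oriented plaquettes whose boundaries sum to $\ell$, over $\mathbb Z$ for $U(N)$ and modulo $N$ for $SU(N)$. For a rectangle it is the usual area. The real interval in [SZZ] is longer than ours. What is new is analyticity, convergence of the series, and decay estimates uniform in $N$.

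### Method

The main step is a maximum principle on an operator-norm tube in the complexified group. It is inspired by complex Langevin dynamics [P], Lüscher's Poisson equation for trivializing maps [L], and the use of curvature in [SZZ]. The resulting inequality passes to products without loss. For Hermitian matrices we combine it with a bidiagonal model and a small-field/large-field decomposition.

## 2. An inequality that passes to products

A *block* consists of a compact subset $\Omega$ of a complex manifold, a probability measure $\mu$ on $\Omega$, and a family $\mathcal V$ of holomorphic vector fields. Let $\mathcal O(\Omega)$ denote the functions holomorphic near $\Omega$, and let $\|\cdot\|_\infty$ be the supremum on $\Omega$.

Call $S\in\mathcal O(\Omega)$ *admissible* if $\|vS\|_\infty\le1$ for all $v\in\mathcal V$. Call the block *good* if
$$\Big|\int fe^S\,d\mu\Big|\le\|f\|_\infty\Big|\int e^S\,d\mu\Big|\tag{4}$$
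for all admissible $S$ and all $f\in\mathcal O(\Omega)$. Taking $f=e^{-S}$ then gives
$$\Big|\int e^S\,d\mu\Big|\ge\inf_\Omega|e^S|>0.\tag{5}$$
Write $\langle f\rangle_S=\int fe^S\,d\mu\big/\int e^S\,d\mu$.

**Lemma 4.** Let $\Omega$ be a good block and $\Omega'$ a compact subset of a complex manifold. Let $S,f\in\mathcal O(\Omega\times\Omega')$, with $S(\cdot,y)$ admissible for each $y\in\Omega'$. Integrating over the first variable, put
$$\hat S=\int_0^1\langle S\rangle_{tS}\,dt,\qquad \hat f=\langle f\rangle_S.$$
Then $\hat S,\hat f\in\mathcal O(\Omega')$ and $e^{\hat S}=\int e^S\,d\mu$. For every holomorphic vector field $v$ in the second variable,
$$\|\hat S\|_\infty\le\|S\|_\infty,\qquad\|\hat f\|_\infty\le\|f\|_\infty,\qquad\|v\hat S\|_\infty\le\|vS\|_\infty.$$
Consequently a finite product of good blocks, equipped with the union of their vector fields, is good.

*Proof.* By (5), $\int e^{tS}d\mu$ is nonzero on $[0,1]\times\Omega'$, hence on a neighborhood. Its logarithmic derivative in $t$ is $\langle S\rangle_{tS}$. This gives the first assertions, and also $v\hat S=\langle vS\rangle_S$. The bounds follow from (4).

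If $\Omega'$ is good and $S$ is admissible on the product, then $\hat S$ is admissible. Hence $|\langle\hat f\rangle_{\hat S}|\le\|f\|_\infty$, which is (4) for the product. ∎

## 3. Compact groups are good

Let $\mathfrak k$ be the Lie algebra of $K$, let $\mathfrak g=\mathfrak k_{\mathbb C}$, and let $K_{\mathbb C}\subset GL_N$ be the complexified group. Put
$$\Omega_r=\{g\in K_{\mathbb C}:\|g\|,\|g^{-1}\|\le e^r\}=\{ue^h:u\in K,\ h\in i\mathfrak k,\ \|h\|\le r\}.$$
We equip $\Omega_r$ with the Haar measure of $K$. For $Y\in\mathfrak g$ let $\partial_Yf(g)=\frac d{dt}f(ge^{tY})|_{t=0}$.

Take a basis $(\tau_a)$ of $\mathfrak k$ that is orthonormal for $N\operatorname{Tr}(X^*Y)$. Write $\partial_a=\partial_{\tau_a}$, $\Delta=\sum\partial_a^2$ and $\nabla S=\sum(\partial_aS)\tau_a\in\mathfrak g$.

For $K=SU(N),SO(N),Sp(N/2)$, the Killing form is $2\nu N\operatorname{Tr}(XY)$ with, respectively,
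$$\nu=1,\qquad\frac{N-2}{2N},\qquad\frac{N+2}{2N}.$$
In all three cases $\nu\ge1/6$.

**Proposition 5.** For these three groups and any $r>0$, inequality (4) holds on $\Omega_r$ whenever $\|\nabla S\|\le\frac\nu2\tanh r$ on $\Omega_r$.

*Proof.* The group $K_{\mathbb C}$ is a connected closed submanifold of $M_N(\mathbb C)$ on which $g^{-1}$ is polynomial in $g$. So each $\Omega_{r'}$ is polynomially convex. By the Oka–Weil and Cartan extension theorems [H], any function in $\mathcal O(\Omega_r)$ is a uniform limit of polynomials on some $\Omega_{r'}$ with $r'>r$. Inequality (4) is preserved under limits. Replacing $S$ by $tS$ with $t\uparrow1$, we may therefore assume that $S$ and the test function are polynomials and that the hypothesis is strict. Put
$$\mathcal L=\Delta+\sum_a(\partial_aS)\partial_a.$$

**Step 1: a maximum principle.** *If $f$ is holomorphic and nonconstant on $K_{\mathbb C}$, and $\operatorname{Re}f$ attains its maximum over $\Omega_r$ at $g$, then $\operatorname{Re}\mathcal Lf(g)<0$.*

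After translating $f$ and $S$ on the left by an element of $K$, we may assume $g=e^h$. Let $\ell$ and $Q$ be the differential and the complex Hessian at $0$ of $X\mapsto f(g^{1/2}e^Xg^{1/2})$. Conjugation preserves the bilinear form $\operatorname{Tr}(XY)$, so $\Delta f(g)=\sum_aQ(\tau_a,\tau_a)$.

For $X\in\mathfrak k$, put $X_\pm=g^{\pm1/2}Xg^{\mp1/2}$. The curve
$$e^{tX}ge^{tX}=g^{1/2}\exp\Big(t(X_-+X_+)+\tfrac{t^2}2[X_-,X_+]+O(t^3)\Big)g^{1/2}$$
stays in $\Omega_r$. Hence
$$\operatorname{Re}\big(Q(X_-+X_+,X_-+X_+)+\ell([X_-,X_+])\big)\le0.\tag{6}$$
If $[h,X]=0$, this says $\operatorname{Re}Q(X,X)\le0$. Now suppose $[h,\xi]=\alpha\xi$ with $\alpha>0$, and $X=(\xi-\xi^*)/\sqrt2$. Then $X_-+X_+=2\cosh(\alpha/2)X$ and $[X_-,X_+]=\sinh(\alpha)[\xi,\xi^*]$. So (6) gives
$$\operatorname{Re}Q(X,X)\le-\tfrac12\tanh(\alpha/2)\operatorname{Re}\ell([\xi,\xi^*]).$$

Let $(\xi_j)$ be an orthonormal eigenbasis for the positive part of the self-adjoint operator $\operatorname{ad}h$ on $\mathfrak g$. Its eigenvalues $\alpha_j$ lie in $(0,2r]$. The vectors $X$ obtained from $\xi_j$ and $i\xi_j$, together with an orthonormal basis of the centralizer of $h$ in $\mathfrak k$, form an orthonormal basis of $\mathfrak k$. Summing gives
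$$\operatorname{Re}\Delta f(g)\le-\operatorname{Re}\partial_Tf(g),\qquad T=\sum_j\tanh(\alpha_j/2)[\xi_j,\xi_j^*].\tag{7}$$
Here $\ell(T)=\partial_Tf(g)$ because $T$ commutes with $h$.

Computing the Killing form in the eigenbasis gives, for $Y\in\mathfrak g$,
$$2\nu N\operatorname{Tr}(Yh)=2\sum_j\alpha_jN\operatorname{Tr}(Y[\xi_j,\xi_j^*]).$$
Thus $\sum_j\alpha_j[\xi_j,\xi_j^*]=\nu h$. If $v\in\mathbb C^N$ is a unit vector with $hv=rv$, then $\xi_jv=0$ for all $j$. By concavity of $\tanh$,
$$v^*Tv=\sum_j\tanh(\alpha_j/2)|\xi_j^*v|^2\ge\frac{\tanh r}{2r}\sum_j\alpha_j|\xi_j^*v|^2=\frac\nu2\tanh r.$$
Likewise $v^*Tv\le-\frac\nu2\tanh r$ if $hv=-rv$.

Let $Y=\nabla S(g)-T+\varepsilon h$, with $\varepsilon>0$ small. The form $Y+Y^*$ is negative definite on the $r$-eigenspace of $h$ and positive definite on the $(-r)$-eigenspace. Now
$$(ge^{tY})^*ge^{tY}=e^{2h}+t(Y^*e^{2h}+e^{2h}Y)+O(t^2),$$
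so first-order eigenvalue perturbation shows that $ge^{tY}\in\Omega_r$ for small $t>0$. Therefore $\operatorname{Re}\partial_Yf(g)\le0$. With (7) this gives
$$\operatorname{Re}\mathcal Lf(g)\le-\varepsilon\operatorname{Re}\partial_hf(g).$$

The harmonic function $\zeta\mapsto\operatorname{Re}f(e^{\zeta h})$ on the strip $|\operatorname{Re}\zeta|\le1$ is maximal at $\zeta=1$. If it were constant, $\operatorname{Re}f$ would be maximal at the identity, an interior point of $\Omega_r$, and $f$ would be constant. So Hopf's lemma gives $\operatorname{Re}\partial_hf(g)>0$, proving Step 1.

**Step 2: regularity.** *If $f\in C^\infty(K)$ and $\mathcal Lf$ is a polynomial, then $f$ extends holomorphically to $K_{\mathbb C}$.*

Let $\mathcal P_n\subset L^2(K)$ consist of the polynomials of degree at most $n$. These spaces are translation invariant and have dense union. The orthogonal projection $R_n$ onto $\mathcal P_n^\perp$ commutes with every $\partial_a$. The least eigenvalue $\lambda_n$ of $-\Delta$ on $\mathcal P_n^\perp$ tends to infinity.

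Put $u_n^2=\sum_a\|R_n\partial_af\|_{L^2}^2$, and choose $k\ge1$ with $S\in\mathcal P_k$. For large $n$,
$$R_n\Delta f=-\sum_aR_n\big((\partial_aS)R_{n-k}\partial_af\big),$$
and hence
$$u_n\le\lambda_n^{-1/2}\|R_n\Delta f\|_{L^2}\le C\lambda_n^{-1/2}u_{n-k}.$$
Thus $u_n$ and $\|R_nf\|_{L^2}$ decay faster than any exponential.

On $\mathcal P_n$, the operator $\partial_h$ is self-adjoint with norm at most $n\|h\|$. So for $q\in\mathcal P_n$,
$$|q(ue^h)|\le(\dim\mathcal P_n)^{1/2}e^{n\|h\|}\|q\|_{L^2}.$$
The dimension grows polynomially in $n$. Therefore $\sum_n(R_{n-1}-R_n)f$, with $R_{-1}=1$, converges on every tube and gives the extension.

**Step 3: conclusion.** The elliptic operator $\mathcal L$ has index zero on $C^\infty(K)$. By Steps 1 and 2, its kernel consists of the constants. So its range has codimension one. Since $e^S\mathcal Lf=\sum_a\partial_a(e^S\partial_af)$, the range is exactly $\{\phi:\int\phi e^S=0\}$.

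It follows that every polynomial $\phi$ with $\int\phi e^S=0$ satisfies $\operatorname{Re}\phi\le0$ somewhere on $\Omega_r$: solve $\mathcal Lf=\phi$ and apply Steps 2 and 1. Taking $\phi=1$ shows that $\int e^S\ne0$.

For a polynomial $q$, choose $|\omega|=1$ with $\omega\langle q\rangle_S\ge0$, and take $\phi=\omega(\langle q\rangle_S-q)$. This gives $|\langle q\rangle_S|\le\|q\|_\infty$. ∎

**Proposition 6.** For every $K$, including $U(N)$, the tube $\Omega_3$ is a good block when admissibility means
$$|\partial_YS|\le\frac N{32}\|Y\|_1\qquad(Y\in\mathfrak g).\tag{8}$$

*Proof.* First let $K\ne U(N)$. We have $\partial_YS=-N\operatorname{Tr}(Y\nabla S)$, and the orthogonal projection $M_N\to\mathfrak g$ has norm at most $2$ for $\|\cdot\|_1$. By duality, (8) gives $\|\nabla S\|\le\frac1{16}<\frac1{12}\tanh1$. So Proposition 5 applies, already on $\Omega_1$.

For $U(N)$ we split off the center, as in [Ni]. Write $g=e^{i\theta}g_0$, with $|\operatorname{Im}\theta|\le2$ and $g_0$ in the tube $\Omega_1$ of $SU(N)$, which is a point if $N=1$. Integrate out $g_0$ by Lemma 4. Because of the center of $SU(N)$, the resulting functions are $2\pi/N$-periodic:
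$$\hat S=\sum s_ke^{ikN\theta},\qquad\hat f=\sum f_ke^{ikN\theta}.$$
Put $R=e^{2N}$. Since $|\hat S'|\le N^2/32$ on the strip,
$$\sum_{k\ne0}|s_k|\le\frac N{16(R-1)}\le\frac1{32}.$$
Hence $\int e^{\hat S}d\theta\ne0$, and $|\langle e^{ikN\theta}\rangle_{\hat S}|\le1/\cos(1/32)<3/2$.

Normalize so that $|\hat f|\le1$ and $f_0\ge0$. On each boundary line, $\operatorname{Re}(1-\hat f)$ is nonnegative with mean $1-f_0$. Its Fourier coefficients give $|f_kR^{\pm k}+\bar f_{-k}R^{\mp k}|\le2(1-f_0)$. Therefore $|f_{\pm k}|\le(1-f_0)/\sinh(2Nk)$ for $k\ge1$, and
$$|\langle\hat f\rangle_{\hat S}|\le f_0+3(1-f_0)\sum_{k\ge1}\frac1{\sinh2k}\le1,$$
since the last sum is less than $0.32$. ∎

## 4. Proof of Theorem 2(a), (b) and Corollary 3

By Lemma 4, the product $\Omega_3^E$ is good. On it, $|\operatorname{tr}w|\le e^{3\deg w}$, and a derivative in the variable $U_e$ satisfies
$$|\partial_Y\operatorname{Tr}w|\le\deg_e(w)\,e^{3\deg w}\|Y\|_1.$$
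So $S=zN\operatorname{Tr}V$ is admissible for $|z|\le z_0$. The partition function is nonzero, and
$$\Big|\Big\langle\prod_i\operatorname{tr}w_i\Big\rangle_S\Big|\le e^{3\sum\deg w_i}.\tag{9}$$
Now $F_N'=|E|^{-1}\sum c_w\langle\operatorname{tr}w\rangle_S$ and $\sum|c_w|\le|E|$. This proves (a).

For (b), the action $S=N\sum_{i\ge2}z_i\operatorname{Tr}w_i$ is admissible when $|z_i|\le e^{-3\deg w_i}/(32m)$. The cumulant equals $N^{2-n}\partial_{z_2}\cdots\partial_{z_n}\langle\operatorname{tr}w_1\rangle_S$ at $0$. Cauchy's estimate gives the bound.

For Corollary 3, each edge lies in $2(d-1)$ plaquettes. Thus non-vanishing and (9) hold with $\beta_0=e^{-12}/(64(d-1))$. For $SU(N)$, use instead Proposition 5 with $r=1/4$. Its hypothesis is a bound on a family of vector fields, so Lemma 4 applies. In each edge variable $\|\nabla S\|\le4(d-1)|\beta|e^{4r}$, which is at most $\frac12\tanh\frac14$ when $|\beta|\le1/(90(d-1))$.

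The $n$th Taylor coefficient of $\langle f\rangle$ in $\beta$ is
$$\frac{(N/2)^n}{n!}\sum_{p_1,\dots,p_n}\kappa(f,\operatorname{Tr}U_{p_1},\dots,\operatorname{Tr}U_{p_n}),$$
where the plaquettes are oriented and the cumulants are taken under Haar measure. A cumulant vanishes unless its arguments are connected through shared edges. So each coefficient stabilizes as $E$ grows. With (9) and Cauchy's estimate, this proves convergence.

The same formula, with two arguments $W_\ell,W_{\ell'}$ in place of $f$, shows that the covariance vanishes at $\beta=0$ to order at least $\operatorname{dist}_\infty(\ell,\ell')$. Multiplying one edge variable by a central element shows that a cumulant with $f=W_\ell$ vanishes unless $\ell+\sum\partial p_i=0$, over $\mathbb Z$ or modulo $N$ respectively. So $\langle W_\ell\rangle$ vanishes to order at least $\operatorname{area}(\ell)$. Both decay estimates follow from (9) and the Schwarz lemma. ∎

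## 5. Hermitian models: proof of (1)

### 5.1 Two lemmas

For integers $1\le k\le N$, let $\gamma_k(y)=N^ky^{k-1}e^{-Ny}/(k-1)!$. For $x\ge0$ and $0<a\le1$ we have $x^{k-1}/(k-1)!\le(2/a)^{k-1}e^{ax/2}$. Hence
$$|\gamma_k(y)|\le N(2/a)^{N-1}e^{-aN|y|/2}\qquad\text{if }\operatorname{Re}y\ge a|y|.\tag{10}$$
In particular, $\gamma_k$ gives mass at least $1/2$ to $[0,L]$ when $L\ge4$.

**Lemma 7.** Let $L\ge4$, and let $\mu$ be $\gamma_k(y)\,dy$ conditioned on $[0,L]$. The disc $|y|\le8L$ is a good block when admissibility means $|S'|\le N/(24L)$.

*Proof.* Normalize $S(0)=0$, so that $|S|\le N/3$. When $\int e^Sd\mu\ne0$, put $m_j=\langle y^j\rangle_S$ and $\sigma=\sum_{j\ge1}|m_j|(8L)^{-j}$.

Suppose that the integral is nonzero and that $\sigma\le1/2$. If $f=\sum f_jy^j$ is bounded by $1$ on the disc, Carathéodory's inequality gives $|f_j|(8L)^j\le2(1-|f_0|)$ for $j\ge1$. As in Bohr's theorem, (4) follows for this $S$. By (5), $|\int e^Sd\mu|\ge e^{-N/3}$, so $|m_j|\le e^{2N/3}L^j\le2^NL^j$.

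Let $\varrho$ be the density of $\mu$. Integration by parts gives
$$Nm_{j+1}=(j+k)m_j+\langle y^{j+1}S'\rangle_S-L^{j+1}\frac{\varrho(L)e^{S(L)}}{\int e^Sd\mu}.$$
By (10), the last term has modulus at most $NL^{j+1}4^Ne^{-NL/2}\le NL^{j+1}$.

Let $M=\sup_j|m_j|(2L)^{-j}$, which is finite. Expand $S'$ in its Taylor series and use Cauchy's estimate. For $0\le j<N$ we get
$$\frac{|m_{j+1}|}{(2L)^{j+1}}\le\frac ML+\frac M{24L}\sum_{i\ge0}4^{-i}+\frac12\le\frac{M+1}2.$$
For $j=0$ and $j\ge N$ we already know $|m_j|\le(2L)^j$. Hence $M\le1$, and so $\sigma\le1/3$.

Apply this to $tS$. The set of $t\in[0,1]$ for which the integral is nonzero and $\sigma\le1/2$ contains $0$. It is closed by the lower bound $e^{-N/3}$, and open by the improvement to $1/3$. So it contains $1$. ∎

**Lemma 8.** Assume (Q) or (C), and let $R,\eta>0$. There is $C$, independent of $N$, such that for all Hermitian tuples $Y$, all complex tuples $A$ with $\|A_e\|\le R$, and all $|\zeta|=1$,
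$$|\operatorname{Tr}W(A+\zeta Y)-\operatorname{Tr}W(A)-\zeta^{2p}\operatorname{Tr}W_{2p}(Y)|\le\eta\operatorname{Tr}W_{2p}(Y)+C[Y],$$
where $[Y]=\sum_e(\operatorname{rank}Y_e+\|Y_e\|_2^2)$.

*Proof.* The expression on the left expands into terms with $q$ factors $Y$, where $1\le q<2p$. By Hölder's inequality, each is at most $C\sum_e\|Y_e\|_q^q$. Under (C), apply $x^q\le\eta'x^{2p}+C_{\eta'}$ to the nonzero singular values.

Under (Q), the terms with $q\le2$ are $O([Y])$. The remaining term is $\zeta^3\Lambda(A)$, where $\Lambda$ is the differential of $\operatorname{Tr}W_4$ at $Y$. Let $Q$ be the orthogonal projection onto the sum of the ranges of the $Y_e$. Then $\Lambda(A)=\Lambda(QAQ)$. By linearity we may assume that $A=QAQ$ is Hermitian. For $s>0$,
$$0\le\operatorname{Tr}W_4(Y\pm sA)\le\operatorname{Tr}W_4(Y)\pm s\Lambda(A)+C_s[Y].$$
Taking $s$ large gives the required bound on $|\Lambda(A)|$. ∎

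### 5.2 Bidiagonal coordinates

We use the following form of the Laguerre model of [DE]. A complex Ginibre matrix with entries of variance $1/N$ has the law of $UBU'^{-1}$. Here $U,U'$ are Haar unitary, $B$ is bidiagonal, and all three are independent. The entries of $B$ are independent and nonnegative. Their squares have densities $\gamma_N,\dots,\gamma_1$ on the diagonal and $\gamma_{N-1},\dots,\gamma_1$ below it.

Let $\mathcal J$ index the $d(2N-1)$ bidiagonal positions in $d$ matrices, and let $\gamma_{(j)}$ be the density at position $j$. For $b,c\in\mathbb C^{\mathcal J}$ and $g=(U_e,U'_e)_e\in GL_N^{2d}$, put
$$X_e(g;b,c)=\tfrac1{\sqrt2}\big(U_eB_e(b)U_e'^{-1}+U'_eB_e(c)^TU_e^{-1}\big),$$
where $B_e(b)$ has the entries prescribed by $b$. With $g$ Haar and $y_j\sim\gamma_{(j)}$, the tuple $X(g;\sqrt y,\sqrt y)$ consists of independent GUE matrices.

Write $S(X)=-\lambda N\operatorname{Tr}W(X)$. The Haar integral of $e^{S(X(g;b,c))}$ is invariant under $(b_j,c_j)\mapsto(\omega b_j,\omega^{-1}c_j)$, for each $j$ and each $|\omega|=1$. Indeed, the positions of a bidiagonal matrix form a path between its rows and columns, so these phases can be absorbed into $U_e$ and $U_e'$. Hence there is an entire function $\Phi$ such that
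$$\int e^{S(X(g;b,c))}dg=\Phi\big((b_jc_j)_j\big).\tag{11}$$
For small $\lambda>0$, we have $Z_N=\int_{[0,\infty)^{\mathcal J}}\Phi(y)\prod\gamma_{(j)}(y_j)\,dy_j$.

Let $\theta_0=\pi/4-\delta/(4p)$ and $a=\cos2\theta_0$. For $|\theta|\le\theta_0$ and $\zeta=e^{i\theta}$, define the contour
$$\Gamma=[0,L]\cup\Gamma^+,\qquad\Gamma^+=\{(\sqrt L+\zeta t)^2:t\ge0\}.$$
On $\Gamma^+$ we have $\operatorname{Re}y\ge a|y|$, $|y|\ge L+t^2$ and $|dy|\le\sqrt2\,d|y|$. By (10) we can fix $L\ge4$, depending only on $a$ and $d$, so that for all $N$, all $j$ and all $M\ge L$,
$$2\int_{\Gamma^+\cap\{|y|\ge M\}}|\gamma_{(j)}(y)|\,e^{aN|y|/4}\,|dy|\le e^{-aNM/8}\le\frac1{8dN}.\tag{12}$$

From now on, constants depend only on $W$ and $\delta$, and $|\lambda|\le\rho$ with $\rho$ sufficiently small. The sector $\Sigma$ is the union of the sectors
$$\Sigma_\theta=\{0<|\lambda|<\rho,\ |\arg\lambda+2p\theta|<(\pi-\delta)/2\}.$$

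Let $\mu$ be the product of the laws $\gamma_{(j)}$ conditioned on $[0,L]$, and put $S^0(g,y)=S(X(g;\mathbf 1,y))$. Suppose that $|y_j|\le8L$ and that all components of $g$ lie in $\Omega_6$. Then, in each variable,
$$|\partial_YS^0|\le C|\lambda|N\|Y\|_1,\qquad|\partial_{y_j}S^0|\le C|\lambda|N.\tag{13}$$
The second bound holds because $\partial X/\partial y_j$ has rank one and bounded norm. By Lemmas 4 and 7 and Proposition 6, the small-field integral
$$Z^0=\int\Phi\,d\mu=\iint e^{S^0}dg\,d\mu$$
is nonzero on the disc $|\lambda|\le\rho$. It has a holomorphic logarithm bounded by $C|\lambda|N^2$.

### 5.3 Large fields

For $\mathcal B\subset\mathcal J$, fix $y_j=(\sqrt L+\zeta t_j)^2\in\Gamma^+$ for $j\in\mathcal B$. Let $\Phi_{\mathcal B}$ be the integral of $\Phi$ against $\mu$ in the other coordinates.

**Lemma 9.** We have
$$|\Phi_{\mathcal B}|\le|Z^0|\exp\Big(C|\lambda|N\sum_{j\in\mathcal B}|y_j|^s\Big),$$
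with $s=1$ for $\lambda\in\Sigma_\theta$, and with $s=p$ for every $|\lambda|\le\rho$.

*Proof.* Let $I$ be the set of all row and column indices of positions in $\mathcal B$. If $|I|>N/2$, enlarge $I$ to $\{1,\dots,N\}$. In either case $|I|\le4|\mathcal B|$.

Let $H=U(N-|I|)^{2d}$, acting on the coordinates outside $I$. Its factors are trivial or have size at least $N/2$. Write $g=uv$, with $u$ and $v$ Haar distributed in $U(N)^{2d}$ and $H$. By (13) and Lemma 4, there is a holomorphic $\Psi$ on the tube $\Omega_3^{2d}$ such that
$$e^{\Psi(u)}=\iint e^{S^0(uv,y')}dv\,d\mu(y'),\qquad|\partial_Y\Psi|\le C|\lambda|N\|Y\|_1.$$

The function $\Psi$ is right $H$-invariant. So deleting the $I^c\times I^c$ block of $Y$ does not change $\partial_Y\Psi$, and what remains of $Y$ has trace norm at most $2|I|\,\|Y\|$. Every point of $\Omega_3$ has the form $e^{ih'}e^h$ with $h,h'$ Hermitian, $\|h'\|\le\pi$ and $\|h\|\le3$. Integrating along these exponentials shows that $\Psi$ oscillates by at most $C|\lambda|N|\mathcal B|$ on the tube. Since $\Psi$ is admissible and $Z^0=\int e^\Psi du$, (5) gives
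$$|e^{\Psi(u)}|\le|Z^0|\,e^{C|\lambda|N|\mathcal B|}.\tag{14}$$

Now fix a unitary $u$, and let $(v,y')$ range over its complex block. In (11), take $b_j=c_j=\sqrt L+\zeta t_j$ on $\mathcal B$, and $(b_j,c_j)=(1,y'_j)$ elsewhere. Extend $t$ by zero outside $\mathcal B$. Then
$$X(uv;b,c)=A+\zeta Y,\qquad Y=X(uv;t,t)=X(u;t,t),$$
where $A$ is obtained by setting $t=0$.

The tuple $Y$ is Hermitian, even for complex $v$. It has total rank at most $2|\mathcal B|$ and satisfies $\sum_e\|Y_e\|_q^q\le C\sum t_j^q$ for $1\le q\le2p$. The tuple $A$ has bounded norm, and it differs from $X(uv;\mathbf 1,y')$ by $O(|\mathcal B|)$ in trace norm. Thus $|S(A)-S^0(uv,y')|\le C|\lambda|N|\mathcal B|$.

For $\lambda\in\Sigma_\theta$ we have $\operatorname{Re}(\lambda\zeta^{2p})\ge|\lambda|\sin(\delta/2)$. Lemma 8 with $\eta=\sin(\delta/2)$ then gives
$$\operatorname{Re}\big(S(A+\zeta Y)-S^0(uv,y')\big)\le C|\lambda|N\sum_{j\in\mathcal B}|y_j|^s\tag{15}$$
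with $s=1$. For arbitrary $\lambda$, Hölder's inequality gives (15) with $s=p$.

Apply (4) in the variables $(v,y')$, with action $S^0$ and $f=e^{S(A+\zeta Y)-S^0}$. Use (14) and (15), and then integrate over $u$. ∎

### 5.4 Continuation and remainders

For $\lambda\in\Sigma_\theta$, define
$$Z_N(\lambda)=\int_{\Gamma^{\mathcal J}}\Phi(y)\prod\gamma_{(j)}(y_j)\,dy_j.$$
By (10) and (15), the integrand decays exponentially, uniformly over the allowed $(\lambda,\theta)$. So the integral is holomorphic in $\lambda$. For fixed $\lambda$, the allowed $\theta$ form an interval, and Stokes' theorem shows that the integral is independent of $\theta$. At $\theta=0$ it is the original $Z_N$. This gives the continuation to $\Sigma$.

Let $P_j=\int_0^L\gamma_{(j)}\ge1/2$ and $P=\prod P_j$. Splitting each contour gives $Z_N=PZ^0(1+\mathcal E)$, where
$$\mathcal E=\sum_{\mathcal B\ne\emptyset}\int_{(\Gamma^+)^{\mathcal B}}\frac{\Phi_{\mathcal B}}{Z^0}\prod_{j\in\mathcal B}\frac{\gamma_{(j)}(y_j)}{P_j}\,dy_j.$$
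Take $\rho$ so that $C\rho L^{p-1}\le a/4$, with $C$ from Lemma 9. By (12),
$$|\mathcal E|\le\Big(1+\frac1{8dN}\Big)^{2dN}-1<\frac12.$$
Hence $Z_N\ne0$, and $F_N=N^{-2}(\log P+\log Z^0+\log(1+\mathcal E))$ is holomorphic and uniformly bounded on $\Sigma$.

Fix $\theta$. For $i\ge0$, define $F^{[i]}$ by the same formula with the contours truncated at $|y|=2^iL$. Put $\rho_i=2^{-i(p-1)}\rho$. By the case $s=p$ of Lemma 9, the preceding estimates hold for $F^{[i]}$ on the *full disc* $|\lambda|\le\rho_i$.

Put $D_0=F^{[0]}$ and $D_i=F^{[i]}-F^{[i-1]}$. Apply (12) to a coordinate beyond the truncation. With $\varepsilon_i=Ce^{-cN(2^i-1)}$ for a suitable $c>0$, this gives
$$|D_i|\le\varepsilon_i\ \text{ on }\{|\lambda|\le\rho_i\},\qquad|F_N-F^{[i]}|\le\varepsilon_{i+1}\ \text{ on }\Sigma_\theta\cap\{|\lambda|\le\rho_i\}.$$

Let $T_n$ denote the Taylor polynomial of degree less than $n$. By Cauchy's estimate and the Schwarz lemma, the quantity $(n+1)\varepsilon_i(|\lambda|/\rho_i)^n$ bounds $|D_i-T_nD_i|$ when $|\lambda|\le\rho_i$. It also bounds $|T_nD_i|$ when $|\lambda|\ge\rho_i$.

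Given $\lambda\in\Sigma_\theta$, choose $j$ with $\rho_{j+1}<|\lambda|\le\rho_j$. Use the first bound for $i\le j$ and the second for $i>j$. We obtain
$$\Big|F_N-\sum_{i\ge0}T_nD_i\Big|\le(n+2)|\lambda|^n\sum_{i\ge0}\varepsilon_i\rho_i^{-n}\le C^n\Big(1+\frac nN\Big)^{(p-1)n}|\lambda|^n.$$
The last step uses $x^ke^{-cN(x-1)/2}\le(1+2k/(cN))^k$, with $x=2^i$ and $k=(p-1)n$.

The coefficients of this expansion do not depend on $\theta$, since nearby sectors overlap. Take $\theta=0$. The constant coefficient is real, and so it equals $0$. By Lemma 8 and dominated convergence, $Z_N$ is smooth as $\lambda\downarrow0$, with derivatives given by Wick's formula. Hence the coefficients are the $a_k(N)$. This proves (1). ∎

## 6. The genus expansion

We treat $U(N)$ and GUE together. In the GUE case the letters are the $X_e$, and we write $-\lambda W=zV$, with $V$ as in (3) and $z$ a fixed multiple of $\lambda$.

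For a list of words $s=(w_1,\dots,w_l)$, let $\phi_n(s)$ be the coefficient of $z^n$ in the formal series $\langle\prod\operatorname{tr}w_i\rangle_{zN\operatorname{Tr}V}$.

**Lemma 10.** There is $C_0=C_0(D)\ge1$ such that, for $m=\deg w+Dn\ge1$ and $N\ge2C_0m$,
$$\phi_n(w)=\sum_{g\ge0}\phi_{n,g}(w)N^{-2g},\qquad|\phi_{n,g}(w)|\le C_0^m(C_0m)^{2g}.$$
Each $\phi_{n,g}(w)$ is a polynomial, independent of $N$, in the coefficients of $V$ and the normalized traces of products of the fixed matrices.

*Proof.* We iterate the loop equation, as in [Ch], and count its terms. Words of degree zero are always deleted from the list. Their normalized traces, of modulus at most $1$, become scalar factors.

**The loop equation.** Select the first letter of $w_1$, and let $e$ be its index. In the unitary case, cut each occurrence of $U_e$ just before the letter, and each occurrence of $U_e^{-1}$ just after it. Rotate $w_1$ to start at the selected cut. Write $v^o$ for a word $v$ read from the cut at an occurrence $o$.

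Integrate $\operatorname{tr}(\tau_aw_1)\prod_{i\ge2}\operatorname{tr}w_i$ by parts along $U_e\mapsto e^{t\tau_a}U_e$, and sum over $a$ using
$$\sum_a\tau_aA\tau_a=-\operatorname{tr}A,\qquad\sum_a\operatorname{tr}(\tau_aA)\operatorname{tr}(\tau_aB)=-N^{-2}\operatorname{tr}(AB).$$
The result is
$$\begin{aligned}\phi_n(s)={}&\sum_{o\in w_1}\pm\phi_n(w',w'',w_2,\dots)\\&+N^{-2}\sum_{i\ge2}\sum_{o\in w_i}\pm\phi_n(w_1w_i^o,w_2,\dots,\widehat{w_i},\dots)\\&+\sum_vc_v\sum_{o\in v}\pm\phi_{n-1}(w_1v^o,w_2,\dots).\end{aligned}$$
Here $o$ runs over the other letters with index $e$, and $w_1=w'w''$ is the splitting at $o$. Call the three kinds of moves *splits*, *mergers* and *deformations*.

In a split at letters of opposite exponents, those two letters cancel cyclically, and we erase them. In a split at letters of equal exponents, both pieces have positive degree. For GUE, Gaussian integration by parts gives the same equation, with the two paired letters erased in every move. The boundary conditions are $\phi_{-1}=0$ and $\phi_n(\emptyset)=\delta_{n0}$.

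**Length of a history.** Consider a sequence of moves, finished or not, that starts at $(w)$ and has $g$ mergers and at most $n$ deformations. The total degree never exceeds $m$. The nonnegative quantity $2\sum\deg w_i-l$ falls by at least $1$ at a split. It rises by at most $1$ at a merger and by at most $2D$ at a deformation. So there are at most $2m+g$ splits, and at most $3m+2g$ moves.

**Counting histories.** Every word beyond the first position was created as the second piece of a split and has not changed since. *Mark* such a word if it is later absorbed in a merger. Exactly $g$ words are marked. Record the following data.

1. For each move: its kind, its change of total degree, which new words are deleted, and whether it creates a marked word.
2. The degree of each marked word.
3. For each merger: the position of $o$ among all letters of the marked words then present.
4. The list of degrees at the end.

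There are at most $C^{m+g}\cdot m^g\cdot m^g\cdot2^m$ records, with $C=C(D)$.

Read forwards, a record determines the positions and degrees of the marked words at all times. It therefore determines $i$ and $o$ in each merger. Read backwards from item 4, it then determines all degrees at all times. A split is determined by the degree of $w'$ and by whether cancellation occurred.

So the record and the choices made at deformations determine the history. By (3), the absolute weights of the choices at each deformation sum to at most $1$. Hence histories with $g$ mergers have total absolute weight at most $C_0^m(C_0m/N)^{2g}$.

**Convergence.** After $T$ iterations, every unfinished history has $g\ge(T-3m)/2$. For fixed $N,n,m,V$, the values of $\phi$ at their endpoints are uniformly bounded. Their total contribution therefore tends to zero when $N\ge2C_0m$. The finished histories give the expansion. ∎

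**Lemma 11.** Let $A\ge1$ and $B|z|\le1/e$. Suppose that

- $|b_{n,g}|\le AB^n(A(n+1))^{2g}$;
- $b_n=\sum_gb_{n,g}N^{-2g}$ whenever $2A(n+1)\le N$;
- $|f-\sum_{k<n}b_kz^k|\le A(B|z|)^n$ for $0\le n\le N$.

Then there is $C=C(A)$ such that, for $G\ge1$,
$$\Big|f-\sum_{g<G}N^{-2g}\sum_nb_{n,g}z^n\Big|\le C^G(2G)!\,N^{-2G}.$$

*Proof.* Put $x_n=2A(n+1)/N$, and let $n_0\le N$ be the least $n$ with $x_n>1$. We have $|b_{n,g}z^n|N^{-2g}\le Ae^{-n}4^{-g}x_n^{2g}$.

The error has three parts: the Taylor remainder at $n_0$, the terms with $n<n_0$ and $g\ge G$, and the terms with $n\ge n_0$ and $g<G$. In the last two, $x_n^{2g}\le x_n^{2G}$. So the error is at most $3A\sum_ne^{-n}x_n^{2G}$. Finally, $(n+1)^{2G}\le4^G(2G)!\,e^{(n+1)/2}$. ∎

*Proof of (2) and Theorem 2(c).* As a formal series, $\partial_z(N^{-2}\log Z_N)=\sum c_w\langle\operatorname{tr}w\rangle$. So Lemma 10 gives the first two hypotheses of Lemma 11 for the coefficients of $F_N$. The third follows from (1) and the boundedness of $F_N$ in the Hermitian case, and from Theorem 2(a) in the unitary case. In the Hermitian case, uniqueness of the expansion in $N^{-2}$ identifies the coefficients with the map counts $a_{n,g}$. Decreasing $\rho$ completes the proof of Theorem 1.

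Haar integrals of products of fewer than $N$ entries of the $U_e^{\pm1}$ agree for $SU(N)$ and $U(N)$. Indeed, both vanish unless each net exponent is zero, and in that case the integrand is invariant under scalar phases. So Lemma 10 holds for $SU(N)$ with the same coefficients. ∎

The same argument, using (9), gives the $(2G)!$ bound for Wilson loop expectations, uniformly in the volume. The constant depends on the length of the loop, but the disc of couplings does not.

**Sharpness.** Take $V=(U+U^{-1})/2$ on $U(N)$. The Gessel–Rains identity [Ra] states that
$$\mathbb E\,e^{zN\operatorname{Tr}V}=\sum_k\frac{(zN/2)^{2k}}{k!^2}\,u_k,$$
where $u_k$ counts permutations of $k$ letters with no increasing subsequence longer than $N$. Since $u_k=k!$ for $k\le N$ and $u_{N+1}=(N+1)!-1$,
$$F_N(z)=\frac{z^2}4-\frac{(zN/2)^{2N+2}}{N^2\,(N+1)!^2}+O(z^{2N+4}).$$
Thus $F^{(0)}=z^2/4$, and all other $F^{(g)}$ vanish. By Cauchy's estimate, the supremum of the error on any fixed disc is at least $e^{-CN}$, at every truncation order. Taking $G=N$ shows that $(2G)!$ in Theorem 2(c) cannot be replaced by $(2G)!^s$ for any $s<1$.

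## References

[AA] A. Abdesselam, G. W. Anderson, *Counting colored planar maps free-probabilistically*, arXiv preprint (2012).

[B] T. Buc-d'Alché, *Topological expansion of unitary integrals and maps*, Ann. Inst. H. Poincaré D 13 (2026), 1–79.

[CGM] B. Collins, A. Guionnet, E. Maurel-Segala, *Asymptotics of unitary and orthogonal matrix integrals*, Adv. Math. 222 (2009).

[Ch] S. Chatterjee, *Rigorous solution of strongly coupled SO(N) lattice gauge theory in the large N limit*, Comm. Math. Phys. 366 (2019).

[CNS1] S. Cao, R. Nissim, S. Sheffield, *Expanded regimes of area law for lattice Yang–Mills theories*, arXiv:2505.16585.

[CNS2] S. Cao, R. Nissim, S. Sheffield, *Dynamical approach to area law for lattice Yang–Mills*, preprint (2025).

[DE] I. Dumitriu, A. Edelman, *Matrix models for beta ensembles*, J. Math. Phys. 43 (2002).

[EM] N. Ercolani, K. McLaughlin, *Asymptotics of the partition function for random matrices via Riemann–Hilbert techniques and applications to graphical enumeration*, IMRN (2003).

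[GGN] I. Goulden, M. Guay-Paquet, J. Novak, *Monotone Hurwitz numbers and the HCIZ integral*, Ann. Math. Blaise Pascal 21 (2014).

[GK] R. Gurau, T. Krajewski, *Analyticity results for the cumulants in a random matrix model*, arXiv:1409.1705.

[GM1] A. Guionnet, E. Maurel-Segala, *Combinatorial aspects of matrix models*, ALEA 1 (2006).

[GM2] A. Guionnet, E. Maurel-Segala, *Matrix models at low temperature*, arXiv:2210.05239.

[GN] A. Guionnet, J. Novak, *Asymptotics of unitary multimatrix models: the Schwinger–Dyson lattice and topological recursion*, arXiv:1401.2703.

[H] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, North-Holland.

[J] J. Jafarov, *Wilson loop expectations in SU(N) lattice gauge theory*, preprint (2016).

[KRS] T. Krajewski, V. Rivasseau, V. Sazonov, *Constructive matrix theory for higher order interaction II*, arXiv:1910.13261.

[L] M. Lüscher, *Trivializing maps, the Wilson flow and the HMC algorithm*, Comm. Math. Phys. 293 (2010).

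[M] E. Maurel-Segala, *High order expansion of matrix models and enumeration of maps*, arXiv:math/0608192.

[Ni] R. Nissim, *U(N) lattice Yang–Mills in the 't Hooft regime*, arXiv:2510.22788.

[No] J. Novak, *On the complex asymptotics of the HCIZ and BGW integrals*, arXiv:2006.04304; *Topological expansion of oscillatory BGW and HCIZ integrals at strong coupling*, arXiv:2203.10746.

[OS] K. Osterwalder, E. Seiler, *Gauge field theories on a lattice*, Ann. Phys. 110 (1978).

[P] G. Parisi, *On complex probabilities*, Phys. Lett. B 131 (1983).

[PS] F. Parraud, K. Schnelli, *The free energy of matrix models*, Probab. Theory Related Fields 193 (2025).

[Ra] E. Rains, *Increasing subsequences and the classical groups*, Electron. J. Combin. 5 (1998).

[Ri] V. Rivasseau, *Constructive matrix theory*, arXiv:0706.1224.

[So] A. Sokal, *An improvement of Watson's theorem on Borel summability*, J. Math. Phys. 21 (1980).

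[SZZ] H. Shen, R. Zhu, X. Zhu, *A stochastic analysis approach to lattice Yang–Mills at strong coupling*, Comm. Math. Phys. 400 (2023).
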